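\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\head}[1]{\par\medskip\noindent{\it #1}}
\newcommand{\entry}{\par\smallskip\noindent}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Invariance of Plurigenera}
\centerline{\bf for Lipschitz Equisingular Families}

\bigskip

\bigskip
We extend the invariance of the plurigenera to families whose fibers have arbitrary singularities, provided that the singularities stay constant in the Lipschitz sense of Mostowski.

\head{Main Theorem.} Let $X$ be a reduced complex space of pure dimension $n+1$ and let $\pi:X\to\Delta$ be a proper holomorphic map to the open unit disk. Assume that the family is Lipschitz equisingular, with open stratum $X^\circ$.

\smallskip\noindent
(a) If $X$ is K\"ahler (for example, if $\pi$ is projective), or if all fibers are Moishezon, then for each $m\geq1$ the plurigenus $P_m(X_t)$ is the same for all $t\in\Delta$.

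\smallskip\noindent
(b) Without either assumption, there is a proper modification $\tilde X\to X$, biholomorphic over $X^\circ$, such that $\tilde X$ is a manifold, $\tilde X\to\Delta$ is a submersion, and $\tilde X-X^\circ$ is a divisor with simple normal crossings relative to $\Delta$.

\head{Notations and Terminology.} The fiber $X_t=\pi^{-1}(t)$ carries its reduced structure. It need not be normal or irreducible. We put $P_m(X_t)=\dim\Gamma(X'_t,mK_{X'_t})$, where $X'_t$ is any resolution of singularities of $X_t$.

\medskip
A {\it chart} of $X$ identifies an open subset of $X$ with a closed analytic subset of an open subset of $\C^N\times\Delta$, so that $\pi$ becomes the projection $(z,t)\mapsto t$. A {\it stratification of the family} is a sequence of closed analytic subsets
$$
\emptyset=S_{-1}\subset S_0\subset\cdots\subset S_n=X
$$
such that each $S_j^\circ=S_j-S_{j-1}$ is either empty or a manifold of pure dimension $j+1$ on which $\pi$ is a submersion. Thus strata are indexed by their fiber dimension. We write $X^\circ=S_n^\circ$. The closure $Z_j$ of $S_j^\circ$ is analytic, and $Z_{j,t}=Z_j\cap X_t$ is empty or of pure dimension $j$. For $q\in S_j^\circ$ we denote by $T_q$ the tangent space of $S_j^\circ$ at $q$, and by $V_q$ the kernel of $d\pi$ on $T_q$.

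\medskip
Real tangent vectors are identified with vectors of type $(1,0)$. A {\it stratified field} $\xi$ assigns to each point $q$ a vector $\xi(q)\in T_q$, and is required to be locally Lipschitz as a $\C^{N+1}$-valued function in every chart. Distances in a chart are always the Euclidean distances of $\C^{N+1}$. We call $\xi$ {\it projectable} if $d\pi(\xi)$ is constant, and {\it vertical} if $d\pi(\xi)=0$.

\medskip
The family is {\it Lipschitz equisingular} if it has a stratification with the following property.

\medskip\noindent
(L) Every point of $X$ lies in a chart $\Omega$ for which there is a constant $C$ such that, whenever $q\in S_j^\circ\cap\Omega$ and $v\in T_q$ satisfy $|v|\leq\min(1,\dist(q,S_{j-1}))$, there is a stratified field $\xi$ on $\Omega$ with $\xi(q)=v$ whose supremum and Lipschitz constant are at most $C$.

\medskip
Every Lipschitz stratification in the sense of Mostowski [Mo85] satisfies (L). Indeed, for such a stratification a Lipschitz field tangent to the strata, given on $S_{j-1}\cup\{q\}$, extends to $X$ with controlled Lipschitz constant [Pa88, Pa94]. One applies this to the field equal to $0$ on $S_{j-1}$ and to $v$ at $q$. A smooth family satisfies (L) with $S_{n-1}=\emptyset$. The family of projective cones over a smooth projective family satisfies (L) with the vertices as the only lower stratum. In general it is not locally a holomorphic product.

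\medskip
The letters $C$ and $c$ denote positive constants which may change from line to line.

\head{History and Sketch of the Proof of the Main Theorem.} Siu proved the invariance of the plurigenera for smooth projective families, first of general type [Si98] and then without that assumption [Si02]. P\u aun [P07] simplified the proof. Rao and Tsai [RT22] treated smooth families of Moishezon manifolds. Li, P\u aun, Wang and Zhou [LPWZ26] proved Siu's conjecture for smooth families with K\"ahler total space, and Liu and Wan [LW26] proved its logarithmic version.

For singular fibers, Kawamata [Ka99] and Takayama [Ta07] proved invariance in projective families with canonical singularities. For worse singularities one has in general only lower semicontinuity [Ta07]. For instance, $P_m$ drops from $1$ to $0$ when smooth quartic surfaces degenerate to a cone. Some equisingularity condition is therefore needed. The question of which conditions yield a simultaneous resolution goes back to Zariski and Teissier [Te80]. The closest results known to us are those of Laufer [La87] for surface singularities and of Villamayor [Vi00] for hypersurfaces which are equisingular in Zariski's sense, that is, in terms of iterated discriminants. Condition (L) is metric, and it puts no restriction on the dimension, the embedding dimension, or the singular locus.

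\medskip
The new part of the Main Theorem is (b). Part (a) follows from it and from the theorems for smooth families, which we use and do not reprove. We do not obtain (a) for arbitrary Whitney stratifications, nor for families which are only assumed to be bi-Lipschitz trivial. Our proof needs (L) along every stratum.

\medskip
To prove (b) we construct a normal modification $Y$ of $X$ on which $\partial/\partial t$ lifts locally to a holomorphic vector field. Then $Y$ is locally a product over $\Delta$, and a functorial resolution of $Y$ is smooth over $\Delta$. The space $Y$ has to meet two opposing requirements. It must be small enough that Lipschitz flows move its points uniformly continuously. It must also be large enough that the geometry of the strata near $x$ converges when $x$ tends to a point of $Y$. We achieve both by recording, for $x\in X^\circ$, the shapes of the configurations formed by $x$ and three points of the lower strata.

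Near a point of $Y$ we then start from $\partial/\partial t$ and project successively to the tangent spaces of the nearby strata, in order of increasing dimension. At each step we average over the nearest sheets. The result is a holomorphic vector field $\eta$ on a dense open set. At each single point, $\eta$ agrees with some stratified field whose Lipschitz norm is uniformly bounded. For this reason the flow of $\eta$ exists for a uniform time, and it extends to $Y$ by Riemann's extension theorem.

Successive projections along a chain of nearby strata come from Mostowski's work [Mo85], where the projections are orthogonal and so not holomorphic. Recording shapes by blowing up a diagonal is the device of Fulton and MacPherson [FM94]. Examining a stratification at all scales around a moving point is close in spirit to Halupczok [Ha14].

\head{Lemma 1.} There is a stratified field $\xi_0$ on $X$ with $d\pi(\xi_0)=1$. If $\xi$ is projectable with $d\pi(\xi)=b$, then its flow at real time $\tau$ maps $S_j^\circ\cap X_t$ onto $S_j^\circ\cap X_{t+b\tau}$ and $Z_{j,t}$ onto $Z_{j,t+b\tau}$, whenever $t$ and $t+b\tau$ lie in $\Delta$.

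\head{Proof.} By (L), near each point there is a stratified field $\xi$ with $d\pi(\xi)\neq0$. Divide it by $d\pi(\xi)$ and patch these fields by a partition of unity. This gives $\xi_0$.

In a chart a stratified field extends locally to a Lipschitz field on $\C^{N+1}$, so its integral curves are unique. Through each point of $S_j^\circ$ there is an integral curve lying in $S_j^\circ$. By uniqueness it cannot reach another stratum in finite time. Since $\pi$ is proper, the flow exists as long as its projection stays in $\Delta$. It consists of homeomorphisms, so it also preserves the closures $Z_j$. Q.E.D.

\bigskip
We now construct $Y$. For a reduced complex space $B$ let ${\cal C}(B)$ be the Barlet space of compact cycles. We use the following facts.

\medskip\noindent
(i) Let $B\to X$ be proper, and let $T\subset B$ be a pure-dimensional closed analytic subset each of whose components maps onto a component of $X$. Suppose that the fibers of $T$ over the manifold $X^\circ$ all have the same pure dimension. Then these fibers, with suitable positive multiplicities, define a holomorphic map $X^\circ\to{\cal C}(B)$. The closure of its graph is analytic and proper over $X$ [Ba75, Ba80].

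\smallskip\noindent
(ii) The support of a cycle depends continuously on the cycle in the Hausdorff distance, and the cycles with a given support form a discrete set [Ba75].

\smallskip\noindent
(iii) If $B$ is K\"ahler, so is ${\cal C}(B)$ [BV89, Va89].

\medskip
Let $B$ be the blow-up of the reduced space $X\times_\Delta X\times_\Delta X\times_\Delta X$ along the diagonal $\{(x,x,x,x)\}$, mapped to $X$ by the first projection. Over a chart, $B$ is the closure of the set of points
$$
\bigl(x,a_1,a_2,a_3,[a_1-x:a_2-x:a_3-x]\bigr),
$$
where the last entry lies in ${\bf P}^{3N-1}$. For $0\leq i,j<n$ with $Z_i$ and $Z_j$ nonempty, and for $x\in X^\circ\cap X_t$, put
$$
H_{ij}(x)=\{x\}\times Z_{j,t}\times Z_{j,t}\times Z_{i,t}.
$$
This set misses the diagonal, so we regard it as a subset of $B$. It has pure dimension $2j+i$. Since $Z_i$ and $Z_j$ are flat over $\Delta$, fact (i) applies to the strict transform of $X\times_\Delta Z_j\times_\Delta Z_j\times_\Delta Z_i$. We obtain holomorphic maps $X^\circ\to{\cal C}(B)$ whose values have supports $H_{ij}(x)$.

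Let $G\to X$ be the Grassmann space of $n$-dimensional quotients of $\Omega^1_{X/\Delta}$, and let $g:X^\circ\to G$ be the Gauss map $x\mapsto V_x$. Define $Y$ to be the normalization of the closure of the image of $X^\circ$ in
$$
G\times\prod_{i,j}{\cal C}(B).
$$
The map $\mu:Y\to X$ is a proper modification which is biholomorphic over $X^\circ$, and we regard $X^\circ$ as an open subset of $Y$. The maps $g$ and $H_{ij}$ extend continuously to $Y$. Each $H_{ij}(y)$ is a compact analytic set of pure dimension $2j+i$.

Give $G$ and $B$ distances which are locally bi-Lipschitz equivalent to the Euclidean distances of local embeddings, and use the Hausdorff distance for compact subsets of $B$. By (ii),
$$
h=\bigl(g,(H_{ij})_{i,j}\bigr)
$$
is a continuous map from $Y$ to a metric space. Its fibers are discrete and lie in fibers of $\mu$, so they are finite.

\medskip
Until the end of Proposition 6 we fix a point $y\in Y-X^\circ$ and put $x_0=\mu(y)$. We may assume that $\pi(x_0)=0$. For a stratified field $\xi$ on $X$, let $\|\xi\|$ be the sum of its suprema and Lipschitz constants on finitely many fixed relatively compact charts which cover $\pi^{-1}(\{|t|\leq1/2\})$.

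We take a small chart at $x_0$, relatively compact in one where (L) holds, which meets only those $S_j$ that contain $x_0$. After a translation and a dilation of $\C^N$, the point $x_0$ is the origin and the chart is closed in $\{|z|<4\}\times\{|t|<t_0\}$. For $x=(z,t)\in X$ with $|z|<2$ and $t$ small, put
$$
\delta_j(x)=\min\bigl(1,\dist(x,S_j\cap X_t)\bigr).
$$
Then $1=\delta_{-1}\geq\delta_0\geq\cdots\geq\delta_n=0$. The flows of the constant multiples of $\xi_0$ show that $\delta_j$ is Lipschitz in $(z,t)$. Hence $\delta_j(x)\leq C\dist(x,S_j)$, and $\delta_j$ either vanishes at $x_0$ or is identically $1$.

Take a field $\xi$ given by (L), cut it off outside our chart, and subtract $d\pi(\xi)\xi_0$. This shows that for $q\in S_j^\circ$ and $v\in V_q$ there is a vertical stratified field $\zeta$ on $X$ with
$$
\zeta(q)=v,\qquad\|\zeta\|\leq C\,{|v|\over\delta_{j-1}(q)}.\leqno{(1)}
$$
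The volumes of the fibers $Z_{j,t}$ are locally bounded. Lelong's monotonicity theorem therefore gives
$$
{\rm vol}_{2j}\bigl(Z_{j,t}\cap\{q:|q-x|<r\}\bigr)\leq Cr^{2j}
\qquad(x\in X_t,\ 0<r\leq1).\leqno{(2)}
$$

\head{Lemma 2.} Let $x(\tau)$ be a $C^1$ path in $X^\circ$ near $x_0$. Suppose that for each $\tau$ its velocity is the value at $x(\tau)$ of some projectable field of norm at most $M$. Then $h(x(\tau))$ and $\log\delta_{n-1}(x(\tau))$ are Lipschitz in $\tau$ with constant $CM$, where $C$ does not depend on the path.

\head{Proof.} Suppose first that the path is an integral curve of a single projectable field $\xi$ with $\|\xi\|\leq M$. By Lemma 1 the flow carries $H_{ij}(x(0))$ onto $H_{ij}(x(\tau))$. Each of the points $x,a_1,a_2,a_3$ moves with speed at most $CM$. Near the diagonal, the vector $w=(a_1-x,a_2-x,a_3-x)$ satisfies
$$
|dw/d\tau|\leq CM|w|,
$$
so $[w]$ also moves with speed at most $CM$. This is the required bound for $H_{ij}$.

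The same differential inequality holds for $w=a-x$ with any $a$ in the fiber of $x$. Taking $a\in S_{n-1}$ gives the bound for $\log\delta_{n-1}$. The lines in $V_x$ are exactly the limits of the secant lines $[a-x]$ as $a\to x$, so the bound for $g$ follows as well.

Next, $h$ is locally Lipschitz on $X^\circ$. Indeed, near a point of $X^\circ$ choose holomorphic coordinates which include $t$, and a cut-off function $\chi$ supported in that coordinate neighborhood. For a constant vector $v$, the field
$$
\chi v+(1-\chi)\,d\pi(v)\,\xi_0
$$
is projectable and has norm $O(|v|)$. Its integral curves are straight segments where $\chi=1$, and the case already treated applies to them. The function $\log\delta_{n-1}$ is locally Lipschitz on $X^\circ$ too.

Finally, consider a general path and fix $\tau$. The point $x(\tau+\epsilon)$ differs by $o(\epsilon)$ from the integral curve through $x(\tau)$ of the field given for $\tau$. Hence $h$ and $\log\delta_{n-1}$ change by at most $CM|\epsilon|+o(\epsilon)$. As this holds for every $\tau$, the lemma follows. Q.E.D.

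\medskip
By a {\it limit configuration at $y$} we mean a tuple $(L_0,\ldots,L_{n-1})$ of subsets of $\C^N$ for which there are points $x_k\in X^\circ\cap X_{t_k}$ tending to $y$ in $Y$, and positive numbers $r_k\to0$, such that
$$
(Z_{j,t_k}-x_k)/r_k\longrightarrow L_j\qquad(0\leq j<n)
$$
in the sense of local convergence of closed sets. Bishop's theorem [Bi64] states that a limit of pure $j$-dimensional analytic sets with locally uniformly bounded volumes is empty or analytic of pure dimension $j$. By (2) it applies to each $L_j$. Every such sequence $(x_k,r_k)$ has a subsequence which yields a limit configuration.

\head{Lemma 3.} Consider all pairs $(A,A')$ such that, in some limit configuration at $y$, the set $A$ is an irreducible component of some $L_j$ with $0\notin A$, and $A'$ is an irreducible component of some $L_i$. Up to the rescalings $(A,A')\mapsto(\lambda A,\lambda A')$ with $\lambda\in\C^*$, there are only countably many such pairs.

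\head{Proof.} Fix $i$ and $j$. The part of $H_{ij}(y)$ over $(x_0,x_0,x_0,x_0)$ is an analytic subset of ${\bf P}^{3N-1}$. Let $E\subset\C^{3N}-\{0\}$ be the cone over it. Then $E$ depends only on $y,i,j$, and
$$
\dim E\leq e:=2j+i+1.
$$
Let $p:E\to\C^N$ be the projection to the first factor. In each irreducible component $E_1$ of $E$, fix a countable dense set of smooth points at which $p|E_1$ has maximal rank.

Let $(A,A')$ be a pair as in the statement. Since $H_{ij}(x_k)\to H_{ij}(y)$, we have $A\times A\times A'\subset E$. Thus there is a holomorphic map
$$
\Theta:\C^*\times A\times A\times A'\to E,\qquad
\Theta(\lambda,\alpha,\beta,\beta')=(\lambda\alpha,\lambda\beta,\lambda\beta').
$$
The closed analytic set $A$ does not contain $0$, so it meets every line through $0$ in a discrete set. Hence $\Theta$ has discrete fibers, and $p\circ\Theta$ has generic rank $j+1$. The source of $\Theta$ is irreducible of dimension $e$. Its image therefore lies in a component $E_1$ of dimension $e$ and contains a nonempty open subset of $E_1$. In particular $p|E_1$ has maximal rank $j+1$.

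One of our countably many fixed points of $E_1$ is thus of the form $w=\Theta(\lambda,\alpha,\beta,\beta')$. The fiber of $p|E_1$ through $w$ is smooth at $w$, of dimension $e-(j+1)=i+j$. It contains the irreducible closed analytic set
$$
\{\lambda\alpha\}\times\lambda A\times\lambda A',
$$
which passes through $w$ and has the same dimension. This set is therefore the unique irreducible component of the fiber through $w$. So $w$ determines $(\lambda A,\lambda A')$. Q.E.D.

\head{Lemma 4.} For $0\leq j\leq n$, the ratio $\delta_j(x)/\delta_{j-1}(x)$ has a limit as $x\in X^\circ$ tends to $y$. Suppose that the limit is $0$. Then there is a linear subspace $W_j\subset\C^N$ of codimension $j$, and for $x\in X^\circ$ near $y$ there is a nonempty finite set
$$
Q_j(x)\subset S_j^\circ\cap\bigl(x+(W_j\times\{0\})\bigr),
$$
with the following properties.

\smallskip\noindent
(a) The cardinality of $Q_j(x)$ is constant, and its points are locally holomorphic functions of $x$.

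\smallskip\noindent
(b) For $q\in Q_j(x)$ we have $|q-x|\leq C\delta_j(x)$ and $\C^N=V_q\oplus W_j$, and the angle between $V_q$ and $W_j$ is bounded below independently of $x$ and $q$.

\head{Proof.} For $j=n$ take $Q_n(x)=\{x\}$, and let $W_n$ be a complement of the plane $g(y)$. From now on let $j<n$.

Since $Y$ is normal, $y$ has a basis of neighborhoods whose intersections with $X^\circ$ are connected. So the set of cluster values at $y$ of a continuous map from $X^\circ$ to a compact metric space is connected. If that set is countable, the map has a limit at $y$.

We apply this to $\delta_j/\delta_{j-1}$. There is nothing to prove if $\delta_j\equiv1$, so assume that $\delta_j(x_0)=0$. Take a sequence $x_k\to y$ along which the ratio has a nonzero limit, and pass to a limit configuration with $r_k=\delta_j(x_k)$. The limit of the ratio is
$$
\dist(0,A)/\dist(0,A'),
$$
where $A$ is a component nearest to $0$ among the components of $L_0,\ldots,L_j$, and $A'$ is one nearest to $0$ among those of $L_0,\ldots,L_{j-1}$. Here $\dist(0,A)=1$. By Lemma 3 only countably many values occur, so the ratio has a limit at $y$.

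\medskip
Assume now that the limit is $0$. Write $t=\pi(x)$ and $D=\delta_{j-1}(x)$. A point $q\in Z_{j,t}$ with $|q-x|\leq D/2$ lies in $S_j^\circ$ and has $\delta_{j-1}(q)\geq D/2$. By (1), each unit vector of $V_q$ is the value of a vertical stratified field with Lipschitz constant at most $C/D$. For two such points $q,q'$ it follows that
$$
\dist(V_q,V_{q'})\leq C|q-q'|/D\leqno{(3)}
$$
in the Grassmannian.

We claim that, if $q$ is a point of $Z_{j,t}$ nearest to $x$, then $V_q$ has a limit as $x\to y$. Let $V$ be a cluster value, attained along $(x_k,q_k)$, and pass to a limit configuration with $r_k=\delta_j(x_k)$. Since $r_k/\delta_{j-1}(x_k)\to0$, the rescaled flows of the fields just described converge to translations by vectors of $V$. So $L_j$ is invariant under these translations, and its components are translates of $V$. Moreover $\dist(0,L_j)=1$. By Lemma 3 there are only countably many cluster values $V$.

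The set of these cluster values is also connected. Indeed, suppose that it splits into two disjoint nonempty compact sets. By (3), for $x$ close to $y$ the planes $V_q$ at all nearest points $q$ are close to the same one of the two sets. The nearest point relation is closed. So a small connected neighborhood of $y$ in $X^\circ$ splits into two disjoint nonempty closed subsets, which is impossible. This proves the claim. We denote the limit by $V$ and put $W_j=V^\perp$.

\medskip
By (3) there is a fixed $\kappa\in(0,1/6)$ such that, for $x$ near $y$ and $q\in Z_{j,t}$ with $|q-x|\leq3\kappa D$, the plane $V_q$ is the graph of a linear map $V\to W_j$ of norm at most $1$. In this ball the projection of $Z_{j,t}$ to $x+V$ is a local biholomorphism, and segments can be lifted as long as their lifts stay in the ball.

Call $q$ a {\it slice point} if $q\in Z_{j,t}\cap(x+W_j)$ and $|q-x|<\kappa D$. Lifting a segment from a nearest point gives a slice point with $|q-x|\leq2\delta_j(x)$. Lifting radii shows that every slice point lies on a graph in $Z_{j,t}$ over the ball of radius $\kappa D$ in $x+V$. These graphs stay within distance $3\kappa D$ of $x$, and those through distinct slice points are disjoint. By (2), the number of slice points is at most some integer $M$ independent of $x$.

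List the distances from $x$ to the slice points in increasing order, and complete the list by repeating $\kappa D$. This gives functions $\rho_1(x)\leq\cdots\leq\rho_{M+1}(x)=\kappa D$. At a slice point the projection $S_j^\circ\to(\C^N/W_j)\times\Delta$ is a local biholomorphism. Hence slice points depend locally holomorphically on $x$. Since $Z_j$ is closed, the functions $\rho_\nu$ are continuous.

In a limit configuration with $r_k=\delta_j(x_k)$, a finite limit of rescaled slice points lies in $L_j\cap V^\perp$. It is therefore the point nearest to $0$ of some component $A'$ of $L_j$. Thus every finite cluster value of $\rho_\nu/\delta_j$ has the form $\dist(0,A')/\dist(0,A)$ for two components of $L_j$. By Lemma 3 each $\rho_\nu/\delta_j$ has a limit in $[1,\infty]$ at $y$.

This limit is finite for $\nu=1$ and infinite for $\nu=M+1$. Let $\nu$ be the last index for which it is finite, and let $Q_j(x)$ consist of the $\nu$ nearest slice points. Near $y$ we have $\rho_\nu<\rho_{\nu+1}$ and $\rho_\nu\leq C\delta_j$, so (a) and (b) hold. Q.E.D.

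\head{Lemma 5.} There are a neighborhood $U$ of $y$ in $Y$, a constant $C$, and a holomorphic vector field $\eta$ on $U\cap X^\circ$ with the following property. For each $x\in U\cap X^\circ$ there is a stratified field $\xi$ on $X$ with
$$
d\pi(\xi)\equiv1,\qquad\|\xi\|\leq C,\qquad\xi(x)=\eta(x).
$$

\head{Proof.} Let $j_1<\cdots<j_\ell=n$ be the indices for which the limit in Lemma 4 is $0$, and put $j_0=-1$. The other limits are positive. So for $x$ near $y$, $1\leq a\leq\ell$, and $q\in Q_{j_a}(x)$, we have
$$
\delta_{j_{a-1}}(x)\leq C\delta_{j_a-1}(x)\leq2C\delta_{j_a-1}(q).\leqno{(4)}
$$
For such a point $q$, let $\Pi_q:\C^{N+1}\to T_q$ be the linear projection along $W_{j_a}\times\{0\}$. Since $T_q=V_q\oplus\C\,\xi_0(q)$ and $\xi_0$ is bounded, Lemma 4(b) shows that these projections are uniformly bounded. They preserve the last coordinate and depend holomorphically on $q$.

Define vectors in $\C^{N+1}$ by
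$$
v_0(x)={\partial\over\partial t},\qquad
v_a(x)={1\over\#Q_{j_a}(x)}\sum_{q\in Q_{j_a}(x)}\Pi_q\bigl(v_{a-1}(x)\bigr).
$$
By Lemma 4(a) they are single-valued holomorphic functions of $x\in X^\circ$ near $y$. Their last coordinate is $1$. We show by induction on $a$ that for each $x$ there is a stratified field $\xi$ with
$$
d\pi(\xi)\equiv1,\qquad\|\xi\|\leq C,\qquad
|\xi(x)-v_a(x)|\leq C\delta_{j_a}(x),\leqno{(5)}
$$
where $C$ is independent of $x$.

For $a=0$ take $\xi_0$. Suppose that $\xi$ satisfies (5) for $a-1$, and let $q\in Q_{j_a}(x)$. Since $\xi(q)\in T_q$, the vector
$$
w_q=\Pi_q\bigl(v_{a-1}(x)\bigr)-\xi(q)=\Pi_q\bigl(v_{a-1}(x)-\xi(q)\bigr)
$$
lies in $V_q$. By Lemma 4(b) and (4),
$$
|w_q|\leq C\bigl(\delta_{j_{a-1}}(x)+|q-x|\bigr)\leq C\delta_{j_a-1}(q).
$$
By (1) there is a vertical stratified field $\zeta_q$ with $\zeta_q(q)=w_q$ and $\|\zeta_q\|\leq C$. The field $\xi+\zeta_q$ takes the value $\Pi_q(v_{a-1}(x))$ at $q$. Its value at $x$ differs from this by at most $C|q-x|\leq C\delta_{j_a}(x)$. The average of the fields $\xi+\zeta_q$ over $q\in Q_{j_a}(x)$ therefore satisfies (5) for $a$.

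Since $\delta_n=0$, the field $\eta=v_\ell$ has the required property. Q.E.D.

\head{Proposition 6.} Near $y$ the pair $(Y,Y-X^\circ)$ is holomorphically a product over $\Delta$.

\head{Proof.} Let $U$ and $\eta$ be as in Lemma 5. Shrink $U$ so that it is a closed analytic subset of a bounded open set in some complex Euclidean space. Since $h$ has finite fibers, $y$ has a relatively compact neighborhood $U_1$ in $U$ with $h(y)\notin h(\partial U_1)$. Choose $b>0$ with $2b\leq\dist(h(y),h(\partial U_1))$, and put
$$
U_2=\{y'\in U_1:\dist(h(y'),h(y))<b\}.
$$

Consider an integral curve of $e^{\sqrt{-1}\,\theta}\eta$, with $\theta$ real, which starts in $U_2\cap X^\circ$. By Lemmas 5 and 2, both $h$ and $\log\delta_{n-1}$ vary along it with speed at most a fixed constant $C$. Put $\epsilon=b/C$. Before time $\epsilon$ the bound for $h$ prevents the curve from reaching $\partial U_1$, and the bound for $\log\delta_{n-1}$ keeps it away from $Y-X^\circ$. So the curve exists up to time $\epsilon$, and the complex flow of $\eta$ is a holomorphic map
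$$
\Phi:(U_2\cap X^\circ)\times\{|\tau|<\epsilon\}\longrightarrow U_1\cap X^\circ.
$$

This map is bounded and $Y$ is normal. By Riemann's extension theorem, $\Phi$ extends to a holomorphic map from $U_2\times\{|\tau|<\epsilon\}$ to $U$. Write $t$ also for $\pi\circ\mu$. By density, the extension satisfies the local group law and $t(\Phi(y',\tau))=t(y')+\tau$. It maps $X^\circ$ into $X^\circ$ at times $\tau$ and $-\tau$, so near $y$ it also preserves $Y-X^\circ$. Hence
$$
y'\longmapsto\bigl(\Phi(y',-t(y')),\,t(y')\bigr)
$$
is an isomorphism from a neighborhood of $y$ onto a neighborhood of $(y,0)$ in $Y_0\times\Delta$, with inverse $\Phi$. It respects $Y-X^\circ$. Q.E.D.

\head{Final Step of the Proof of the Main Theorem.} The point $y\in Y-X^\circ$ was arbitrary, and $\pi$ is a submersion on $X^\circ$. So the pair $(Y,Y-X^\circ)$ is locally a product over $\Delta$ at every point.

We use functorial resolution of singularities [BM97, Wl09] in the following form. Let $R$ be a nowhere dense closed analytic subset of a reduced complex space, containing the singular locus. Then there is a resolution, obtained by a locally finite sequence of blow-ups with centers over $R$, on which the preimage of $R$ is a simple normal crossing divisor. It commutes with open embeddings and with taking the product with a manifold.

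Let $\tilde X\to Y$ be this resolution for $R=Y-X^\circ$. Over a product neighborhood in $Y$, it is the product of a disk with the resolution of the fiber. Hence $\tilde X\to\Delta$ is a proper submersion, and $\tilde X-X^\circ$ has simple normal crossings relative to $\Delta$. This proves (b).

\medskip
The set $X^\circ\cap X_t$ is dense both in $X_t$ and in the fiber $\tilde X_t$. So $\tilde X_t\to X_t$ is a resolution for every $t$, and
$$
P_m(X_t)=\dim\Gamma(\tilde X_t,mK_{\tilde X_t}).
$$
The plurigenera are constant in a proper holomorphic submersion over a disk if all fibers are Moishezon [RT22], or if the total space is K\"ahler [LPWZ26]. We apply these theorems to each connected component of $\tilde X$.

If the $X_t$ are Moishezon, so are the $\tilde X_t$, and we are done. Suppose that $X$ is K\"ahler, and restrict to a relatively compact subdisk. The K\"ahler property passes to products and closed subspaces. Over relatively compact sets it also passes to the sources of finite and of projective morphisms [Va89]. Thus $G$ and $B$ are K\"ahler, ${\cal C}(B)$ is K\"ahler by (iii), and so are $Y$ and $\tilde X$. Therefore $P_m(X_t)$ is constant on every relatively compact subdisk, and hence on $\Delta$. This proves (a). Q.E.D.

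\bigskip\noindent
{\it References.}

\entry [Ba75] Barlet, D.: Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie, Lecture Notes in Math. 482 (1975), 1--158.

\entry [Ba80] Barlet, D.: Majoration du volume des fibres g\'en\'eriques et forme g\'eom\'etrique du th\'eor\`eme d'aplatissement, Lecture Notes in Math. 822 (1980), 1--17.

\entry [BV89] Barlet, D., Varouchas, J.: Fonctions holomorphes sur l'espace des cycles, Bull. Soc. Math. France 117 (1989), 327--341.

\entry [BM97] Bierstone, E., Milman, P.: Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent. Math. 128 (1997), 207--302.

\entry [Bi64] Bishop, E.: Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964), 289--304.

\entry [FM94] Fulton, W., MacPherson, R.: A compactification of configuration spaces, Ann. of Math. 139 (1994), 183--225.

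\entry [Ha14] Halupczok, I.: Non-Archimedean Whitney stratifications, Proc. London Math. Soc. 109 (2014), 1304--1362.

\entry [Ka99] Kawamata, Y.: Deformations of canonical singularities, J. Amer. Math. Soc. 12 (1999), 85--92.

\entry [La87] Laufer, H.: Strong simultaneous resolution for surface singularities, Adv. Stud. Pure Math. 8 (1987), 207--214.

\entry [LPWZ26] Li, Y., P\u aun, M., Wang, Z., Zhou, X.: Psh variation of singular K\"ahler-Einstein metrics and invariance of plurigenera for smooth K\"ahler families, arXiv:2610.07826.

\entry [LW26] Liu, K., Wan, X.: Invariance of logarithmic plurigenera and adjoint volumes in K\"ahler families, arXiv:2610.26519.

\entry [Mo85] Mostowski, T.: Lipschitz equisingularity, Dissertationes Math. 243 (1985).

\entry [Pa88] Parusi\'nski, A.: Lipschitz properties of semi-analytic sets, Ann. Inst. Fourier 38 (1988), no.~4, 189--213.

\entry [Pa94] Parusi\'nski, A.: Lipschitz stratification of subanalytic sets, Ann. Sci. \'Ec. Norm. Sup. 27 (1994), 661--696.

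\entry [P07] P\u aun, M.: Siu's invariance of plurigenera: a one-tower proof, J. Differential Geom. 76 (2007), 485--493.

\entry [RT22] Rao, S., Tsai, I-H.: Invariance of plurigenera and Chow-type lemma, Asian J. Math. 26 (2022), 507--554.

\entry [Si98] Siu, Y.-T.: Invariance of plurigenera, Invent. Math. 134 (1998), 661--673.

\entry [Si02] Siu, Y.-T.: Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type, in {\it Complex Geometry} (G\"ottingen, 2000), Springer 2002, 223--277.

\entry [Ta07] Takayama, S.: On the invariance and the lower semi-continuity of plurigenera of algebraic varieties, J. Algebraic Geom. 16 (2007), 1--18.

\entry [Te80] Teissier, B.: R\'esolution simultan\'ee I, II, in {\it S\'eminaire sur les singularit\'es des surfaces}, Lecture Notes in Math. 777 (1980).

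\entry [Va89] Varouchas, J.: K\"ahler spaces and proper open morphisms, Math. Ann. 283 (1989), 13--52.

\entry [Vi00] Villamayor, O.: On equiresolution and a question of Zariski, Acta Math. 185 (2000), 123--159.

\entry [Wl09] W\l odarczyk, J.: Resolution of singularities of analytic spaces, in {\it Proceedings of G\"okova Geometry-Topology Conference 2008} (2009), 31--63.

\end{document}
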